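\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,text={150mm,230mm},centering]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\cb{\mathbb{C}}
\def\rb{\mathbb{R}}
\def\qb{\mathbb{Q}}
\def\pb{\mathbb{P}}
\def\hb{\mathbb{H}}
\def\oc{\mathscr{O}}
\def\gs{\mathscr{G}}
\def\as{\mathscr{A}}
\def\ns{\mathscr{N}}
\def\xc{\mathcal{X}}
\def\dbar{\bar{\partial}}
\def\ctr{\mathbin{\lrcorner}}

\begin{document}

\title[Hyperbolicity of K\"ahler moduli]{Kobayashi hyperbolicity of moduli of minimal K\"ahler manifolds, with and without polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
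We study the Kobayashi pseudo-metric on the moduli of compact K\"ahler manifolds $X$ with semi-ample canonical bundle, without imposing a polarization. Its null vectors span an explicit subspace of $H^1(X,T_X)$, which is also spanned by tangent vectors of entire curves. The unpolarized moduli is Kobayashi hyperbolic if and only if all small deformations of $X$ are projective. We also prove that the base of a family of such manifolds is Kobayashi hyperbolic modulo its isotrivial locus if the family carries a locally constant K\"ahler class, or if each fiber is projective.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Hyperbolicity of moduli without polarization}
The Brody hyperbolicity of moduli of polarized projective manifolds is due to Viehweg--Zuo \cite{VZ03} when the canonical bundle is ample, to Popa--Taji--Wu \cite{PTW19} when it is big and nef, and to Deng \cite{Den18,Den22} when it is semi-ample. The last result fails for arbitrary families of K\"ahler manifolds, as the twistor families of K3 surfaces show. In this paper we determine exactly the directions in which hyperbolicity is lost.

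We call a connected compact K\"ahler manifold $X$ \emph{minimal} if $K_X$ is semi-ample. A \emph{family} is a smooth proper holomorphic map $f:U\to V$ onto a reduced complex space whose fibers are minimal K\"ahler manifolds. The morphism $f$ is not assumed to be projective, or even locally K\"ahler. A family is \emph{effectively parametrized} if its Kodaira--Spencer map is everywhere injective.

Let $\varphi:X\to Z$ be the Iitaka fibration of a minimal $X$. Let $\gs_1$ be the direct image on $Z$ of the sheaf of holomorphic vector fields tangent to the fibers of $\varphi$. We will see that $H^1(Z,\gs_1)$ injects into $H^1(X,T_X)$. Put
\[
\ns_X:=H^1(Z,\gs_1)+H^0(X,\Lambda^2T_X)\ctr H^{1,1}(X)\ \subset\ H^1(X,T_X),
\]
where the second term is the span of the contractions of holomorphic bivector fields with $(1,1)$-classes.

\begin{thmx}[Degeneracy of the Kobayashi metric of moduli]\label{A}
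Let $X$ be a minimal K\"ahler manifold.
\begin{enumerate}
\item The Kodaira--Spencer classes at $0$ of all families over the unit disc with central fiber $X$ form a bounded subset of $H^1(X,T_X)/\ns_X$.
\item The space $\ns_X$ is spanned by the Kodaira--Spencer classes at $0$ of effectively parametrized families over $\cb$ with central fiber $X$.
\end{enumerate}
\end{thmx}

Thus $\ns_X$ is precisely the span of the null vectors of the Kobayashi--Royden pseudo-metric of the unpolarized moduli. For example, $\ns_X=0$ if $X$ is of general type, $\ns_X=H^1(X,T_X)$ if $X$ is hyperk\"ahler, and $\dim\ns_X=p_g(X)$ if $X$ is a surface of Kodaira dimension one.

\subsection{Main tools: cyclic covers and Lefschetz operators}
As in \cite{VZ03}, we take a root of a pluricanonical form and apply the Higgs field of the resulting cyclic cover to it repeatedly. Using all these iterates together to offset unwanted curvature terms is an idea from \cite{TY15,Sch17,BPW17,Den22}. On a disc we have no big line bundle to produce the pluricanonical form. We obtain it instead from the $L^{2/m}$ iteration of Berndtsson--P\u{a}un \cite{BP10}.

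Two further ingredients are needed. The first is a Torelli theorem at every point. The first iterate is injective when $K_X$ is big, by vanishing theorems \cite{VZ03,PTW19,Den22}. For smaller Kodaira dimension, Deng \cite{Den18} proved generic injectivity by a global argument on an algebraic base. In Theorem~\ref{D} we compute its kernel on each fiber.

The second ingredient replaces the polarization. We let \emph{all} Lefschetz operators coming from $H^2(X,\cb)$ act on the cohomology of the cover, in the manner of Looijenga--Lunts \cite{LL97} and Verbitsky \cite{Ver96}. They generate a flat algebra. The multiplicity space of the relevant simple module is a polarized variation of Hodge structures, even though the family is not polarized.

\subsection{Pseudo Kobayashi hyperbolicity}
For a family $f:U\to V$, the \emph{isotrivial locus} $\Sigma_f$ is the set of $y\in V$ such that $f$ becomes trivial along some nonconstant holomorphic germ $(\cb,0)\to(V,y)$. We say that $V$ is \emph{Kobayashi hyperbolic modulo $\Sigma_f$} if the Kobayashi pseudo-distance satisfies $d_V(y,y')>0$ whenever $y\notin\Sigma_f$ and $y'\neq y$.

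\begin{thmx}[Hyperbolicity of bases]\label{B}
Let $f:U\to V$ be a family. Assume that there is a countable subfield $k\subset\rb$ such that each fiber $U_y$ has a K\"ahler class in $H^2(U_y,k)$. Then $V$ is Kobayashi hyperbolic modulo $\Sigma_f$.
\end{thmx}

The hypothesis holds if $f$ carries a locally constant K\"ahler class, which is the setting of the moduli spaces of Fujiki and Schumacher \cite{Fuj84,Sch84}. With $k=\qb$, it holds whenever the fibers are projective, and no relative polarization is required. The set $\Sigma_f$ is empty for a polarized family with quasi-finite moduli map. It lies in a proper analytic subset if the Kodaira--Spencer map is generically injective.

For projective families over quasi-projective bases, pseudo Kobayashi hyperbolicity under maximal variation is the main theorem of \cite{Den18}, and a big Picard theorem is proved in \cite{DLSZ}. Kobayashi hyperbolicity of effectively parametrized polarized families was proved in \cite{TY15} for canonically polarized fibers, in \cite{Den22} for minimal fibers of general type, and in \cite{BPW17,Sch17,TY18} for Calabi--Yau fibers.

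We also obtain a necessary and sufficient condition for the hypothesis of Theorem~\ref{B} to be superfluous.

\begin{thmx}[Criterion for hyperbolicity]\label{C}
For a minimal K\"ahler manifold $X$, the following are equivalent.
\begin{enumerate}
\item The map $\varphi^*:H^2(Z,\oc_Z)\to H^2(X,\oc_X)$ is surjective.
\item All small deformations of $X$ are projective.
\item For every family $f:U\to V$ over a connected base having $X$ as a fiber, $V$ is Kobayashi hyperbolic modulo $\Sigma_f$.
\item No effectively parametrized family over $\cb$ has $X$ as a fiber.
\end{enumerate}
\end{thmx}

\begin{rem}
Theorem~\ref{A}(ii) concerns the linear span: we do not claim that each vector of $\ns_X$ is tangent to an entire curve. The entire curves we use come from two classical constructions, twistor rotation \cite{HKLR} and regluing by translations \cite{Kod63}. For the latter we have to prove that all fibers are K\"ahler. Results of that kind are known for smooth torus fibrations \cite{CHL19} and for Lagrangian fibrations \cite{SV24}. Deformations in the direction of a bivector contracted with a $(1,1)$-class were studied by Hitchin \cite{Hit12}.
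\end{rem}

\section{Proofs of Theorems}
We first study the cyclic covers of a single manifold. We then prove a Schwarz lemma for families over the unit disc $\Delta$, construct the entire curves, and deduce the theorems.

Throughout, $X$ is minimal of dimension $n$ and Kodaira dimension $\kappa$, and $K:=K_X$. We embed $Z$ in $\pb^N$ so that $K^{m_0}=\varphi^*\oc(1)$. The Fubini--Study metric then gives a metric on $K$ with curvature form $\Theta\geqslant0$, and $\ker\Theta=\ker d\varphi$. A general fiber $F$ of $\varphi$ has torsion canonical bundle. Each K\"ahler class on $F$ therefore contains a Ricci-flat metric \cite{Yau78}, for which all holomorphic tensors are parallel.

Call $\sigma\in H^0(X,K^m)$ \emph{regular} if $m\geqslant2$, $\sigma\neq0$, and the divisor of $\sigma$ is smooth or empty. Levine \cite{Lev83} proved that if such a section exists, then $h^0(K^m)$ is constant under small deformations of $X$. By Grauert's theorem, all sections of $K^m$ then extend over any small deformation with reduced base. In particular, small deformations of $X$ are minimal.

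\subsection{A Torelli theorem}
A polyvector field on $X$ is \emph{vertical} if it is tangent to the general fiber of $\varphi$. Let $\gs_q$ be the direct image of the sheaf of vertical holomorphic $q$-vector fields. It is coherent and torsion free.

For $A=\rb$ or $\oc$, write $H^2_0(X,A)$ for the kernel of $H^2(X,A)\to H^0(Z,R^2\varphi_*A)$. The Leray spectral sequence gives an exact sequence
\begin{equation}\label{leray}
H^2(Z,A)\to H^2_0(X,A)\to H^1(Z,R^1\varphi_*A).
\end{equation}
The first two parts of the next lemma are special cases of results of Enoki and Takegoshi \cite{Eno93,Tak95}.

\begin{lem}\label{vertical}
Let $\omega$ be a K\"ahler form on $X$.
\begin{enumerate}
\item For $m\geqslant2$, a class in $H^q(X,K^m)$ which vanishes on the general fiber of $\varphi$ is zero.
\item Contraction with $\omega$ gives an isomorphism $\gs_q\simeq R^q\varphi_*\oc_X$.
\item Let $\alpha\in H^{1,1}(X)$ satisfy $c_1(K)^\kappa\alpha^{n-\kappa}\neq0$. Then $\xi\mapsto\xi\ctr\alpha$ sends $H^1(Z,\gs_1)$ into $H^2_0(X,\oc)$, and induces an isomorphism onto $H^1(Z,R^1\varphi_*\oc_X)$. In particular, $H^1(Z,\gs_1)\to H^1(X,T_X)$ is injective.
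\end{enumerate}
\end{lem}

\begin{proof}
Represent a class in $H^q(X,K\otimes K^{m-1})$ by a harmonic form $\omega^q\wedge u$, where $u$ has type $(n-q,0)$. Since $\Theta\geqslant0$, the Bochner--Kodaira identity gives $\dbar u=0$ and $D'u=0$. Hence $\Theta\wedge u=0$. This says that $u$, viewed as a section of $\Lambda^qT_X\otimes K^m$, is vertical.

Conversely, a nonzero vertical section restricts to a nonzero parallel tensor on $F$. Its contraction with the Ricci-flat form in $[\omega|_F]$ is parallel and nonzero, so it has nonzero cohomology class. Thus contraction identifies the vertical sections of $\Lambda^qT_X\otimes K^m$ with $H^q(X,K^m)$, and (i) holds. Taking $m=lm_0$ with $l\gg0$ and using Serre vanishing gives (ii).

For (iii), put $d=n-\kappa$, so that $\int_F\alpha^d\neq0$. Given a nonzero holomorphic vector field $v$ on $F$, choose a holomorphic $1$-form $\eta$ on $F$ with $\eta(v)=1$. Contracting $\eta\wedge\alpha^d=0$ with $v$ gives
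\[
\alpha^d=d\cdot\eta\wedge(v\ctr\alpha)\wedge\alpha^{d-1}.
\]
So $v\ctr\alpha$ is not $\dbar$-exact, and the map $\gs_1\to R^1\varphi_*\oc_X$ defined by $\alpha$ is injective. By (ii) the two sheaves have the same Hilbert polynomial, so this map is an isomorphism. The assertion follows from the compatibility of the Leray spectral sequence with cup products.
\end{proof}

Let $\sigma$ be regular with divisor $D$, and let
\[
\pi:W:=\{w\in K\mid w^m=\sigma\}\to X
\]
be the cyclic cover. It is smooth, and K\"ahler classes on $X$ pull back to K\"ahler classes on $W$. Let $H\subset H^*(W,\cb)$ be the eigenspace on which the Galois group acts as it does on $w$. By \cite[Lemma 3.16]{EV92},
\[
H^{p,q}=H^q\big(X,\Omega^p_X(\log D)\otimes K^{-1}\big),\qquad\text{so that}\quad H^{n,q}=H^q(X,K^m).
\]
A section $\tau$ of $K^m$ corresponds to the holomorphic $n$-form $\tilde\tau:=\tau w^{1-m}$. We put $s:=\tilde\sigma$. The identification $T_X=\Omega_X^{n-1}\otimes K^{-1}$ gives a map
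\[
\rho:H^1(X,T_X)\to H^{n-1,1},\qquad \xi\mapsto w\cdot\pi^*\xi .
\]

\begin{thmx}[Torelli property]\label{D}
If $m$ is sufficiently large and divisible and $\sigma$ is general, then $\ker\rho=H^1(Z,\gs_1)$. Consequently, $\rho$ is injective on $\{\xi\mid\xi\ctr\alpha=0\}$ for every $\alpha\in H^{1,1}(X)$ with $c_1(K)^\kappa\alpha^{n-\kappa}\neq0$.
\end{thmx}

\begin{proof}
The residue sequence of $\Omega_X^{n-1}(\log D)$, twisted by $K^{-1}$, reads
\[
0\to T_X\to T_X(-\log D)(D)\to T_D(D)\to0,\qquad T_D(D)=\Omega_D^{n-2}\otimes K^{-1}.
\]
So $\ker\rho$ is the image of $H^0(D,T_D(D))$. On a compact K\"ahler manifold, a holomorphic form $\beta$ with values in the dual of a semi-positive line bundle satisfies $D'\beta=0$ \cite{Dem02}. Hence every $\beta\in H^0(D,T_D(D))$ satisfies $\Theta\wedge\beta=0$. As a twisted vector field, $\beta$ is therefore killed by $d\varphi$.

Write $D=\varphi^*D_Z$ and $T_{X/Z}:=\ker d\varphi$. As $\sigma$ is general, $D$ contains no associated subvariety of the cokernel of $d\varphi:T_X\to\varphi^*T_{\pb^N}$, and $D_Z$ contains no associated subvariety of $R^1\varphi_*T_{X/Z}$. The formation of $T_{X/Z}$ and of its direct image thus commutes with restriction to these divisors. We obtain
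\[
H^0\big(D,T_D(D)\big)=H^0\big(D_Z,\gs_1(D_Z)|_{D_Z}\big).
\]
Since $T_{X/Z}\subset T_X(-\log D)$, the map from this space to $H^1(X,T_X)$ factors through the connecting map to $H^1(Z,\gs_1)$. The latter is surjective, because $H^1(Z,\gs_1(D_Z))=0$ for large $m$. This proves the first assertion, and the second follows from Lemma~\ref{vertical}(iii).
\end{proof}

\subsection{The Lefschetz algebra}\label{lefschetz}
Let $\sigma$ be any regular section. For $\alpha\in H^2(X,\cb)$, let $L_\alpha$ be the cup product with $\pi^*\alpha$ on $H$. For $\alpha$ in a dense Zariski open set, $L_\alpha$ satisfies the hard Lefschetz theorem. It then has a dual operator $\Lambda_\alpha$, which depends rationally on $\alpha$. Let $\as\subset\operatorname{End}(H)$ be the unital associative algebra generated by all $L_\alpha$ and $\Lambda_\alpha$. It contains the degree operator.

Let $G$ act on $H^{p,q}$ as multiplication by $p$, and put $Q(x,y):=\int_Wx\wedge\bar y$. Conjugation by $e^{zG}$, $z\in\cb$, permutes the generators of $\as$, and so does taking adjoints for $Q$. By Weil's formula for the star operator, the Hodge metric of a K\"ahler class $\omega$ on $X$ is
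\begin{equation}\label{weil}
\langle x,y\rangle=Q\big(x,\mathsf{w}_\omega(-1)^Gy\big),
\end{equation}
where $\mathsf{w}_\omega\in\as$ is a universal expression in $L_\omega$ and $\Lambda_\omega$. Thus $\as$ is stable under adjoints for this metric, and is semisimple (cf.\ \cite[\S1]{LL97}).

By \cite{Yau78}, each K\"ahler class of $X$ contains a metric $g$ with Ricci form $-\Theta\leqslant0$. The Bochner formula shows that every holomorphic bivector field $\Pi$ on $X$ is parallel for $g$ and vertical. Let $P\subset T_X$ be the sum of the images of the maps $\Pi:\Omega^1_X\to T_X$. It is a parallel vertical subbundle. A basis of bivector fields gives a parallel, hence split, surjection from a sum of copies of $\Omega_X^1$ onto $P$. Therefore
\begin{equation}\label{HP}
H^1(X,P)=H^0(X,\Lambda^2T_X)\ctr H^{1,1}(X).
\end{equation}

\begin{proposition}\label{module}
There is a graded vector space $R$ with operators $L_\alpha$ and a vector $e\in R$, independent of $m$ and $\sigma$, with the following properties.
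\begin{enumerate}
\item $R$ is a simple $\as$-module, and there is an $\as$-linear injection $R\otimes H^0(X,K^m)\to H$ sending $e\otimes\tau$ to $\tilde\tau$.
\item $(\as s)\cap H^{n-1,1}\subset\rho\big(H^1(X,P)\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $g$ as above, and let $P'$ be the orthogonal complement of $P$. Locally $X$ is a K\"ahler product with tangent bundles $P$ and $P'$, and $K_P:=\det P^*$ is unitary flat. The metric induced by $g$ on $K$ is a constant multiple of the Fubini--Study metric. So pluricanonical forms have constant norm along the leaves of $P$, and are parallel along them. Hence $W$, with the K\"ahler form $\pi^*\omega_g+\varepsilon i\partial\dbar|w|^2$, is locally a product with the same first factor.

We will use that the Laplacian commutes with parallel homomorphisms between bundles of forms, also with unitary flat coefficients.

Let $M$ be the space of harmonic $K_P^{-1}$-valued forms on $X$ which involve only $P^*$ and $\bar P^*$. Its part of type $(\operatorname{rk}P,0)$ is spanned by the tautological section $e$ of $K_P\otimes K_P^{-1}$. Write $\tilde\tau=e\wedge\tau'$, where $\tau'$ is a holomorphic $K_P$-valued form on $W$ of top degree in the second factor. Being closed, $\tau'$ and each $\mu\in M$ are locally pulled back from their respective factors. So $\mu\wedge\tau'$ is harmonic, and we get an injection
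\[
M\otimes H^0(X,K^m)\to H,\qquad\mu\otimes\tau\mapsto\mu\wedge\tau'.
\]

Let $\alpha$ be a harmonic $2$-form on $X$, and let $\alpha_P$ be its component involving only $P^*$ and $\bar P^*$. We claim that
\begin{equation}\label{exact}
(\alpha-\alpha_P)\wedge\tau'\ \text{ is exact.}
\end{equation}
All components of $\alpha$ are harmonic, and those containing a factor of $P'^*$ have zero product with $\tau'$. Two cases remain.

Suppose first that $\alpha$ has type $(0,2)$ and $\alpha_P=0$. By Lemma~\ref{vertical}(ii), there is a holomorphic bivector field whose contraction $\alpha'\in\Lambda^2\bar P^*$ with $\omega_g$ is cohomologous to $\alpha$ on $F$. Both forms are conjugates of holomorphic forms, so they agree pointwise on $T_F\supset P$. Restricting to $P$ gives $\alpha'=0$. Thus $\alpha|_F=0$, and $\alpha\wedge\tilde\tau$ is exact by Lemma~\ref{vertical}(i). The wedge product with $e$ is parallel, and is injective on forms with no factor of $P^*$. So the harmonic part of $\alpha\wedge\tau'$ vanishes.

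Suppose next that $\alpha\in P^*\otimes\bar P'^*$. Each bivector field $\Pi$ gives a parallel map $P^*\to P\simeq\bar P^*$, and these maps are jointly injective. They commute with the product by $\tau'$, and send $\alpha$ to forms covered by the first case. This proves \eqref{exact}.

It follows that $L_\alpha$ preserves $M\otimes H^0(X,K^m)$. It acts on the first factor only, sending $\mu$ to the harmonic part of $\alpha_P\wedge\mu$. The dimensions of the graded pieces of $M$ are symmetric about the middle degree, by the Lefschetz isomorphisms of the parallel form $(\omega_g)_P$. So hard Lefschetz for $L_\alpha$ on $H$ implies hard Lefschetz on $M$, and $\Lambda_\alpha$ also acts through $M$. Put $R:=\as e\subset M$. This does not depend on $m$ or $\sigma$.

To see that $R\simeq\as s$ is simple, note that its commutant is stable under adjoints and is graded by $\operatorname{ad}G$. An element of positive weight kills the generator $s$, so it is zero. By adjunction, so is an element of negative weight. An element of weight zero preserves the line $\cb s$, so it is a scalar. This proves (i).

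Finally, an element of $\as s$ of type $(n-1,1)$ is $\mu\wedge\sigma'$, with $\mu$ a harmonic section of
\[
\Lambda^{\operatorname{rk}P-1}P^*\otimes\bar P^*\otimes K_P^{-1}=P\otimes\bar P^*.
\]
Up to sign, it is the image under $\rho$ of the class of $\mu$ in $H^1(X,P)$.
\end{proof}

\subsection{A Schwarz lemma}
Call a family over a connected base with constant $H^2$ \emph{polarizable} if some constant real class has type $(1,1)$ on all fibers and is K\"ahler on at least one.

\begin{proposition}\label{schwarz}
There is a constant $C_n$, depending only on $n$, with the following property. Let $f:\xc\to\Delta$ be a family with central fiber $X$ and Kodaira--Spencer class $\xi$ at $0$. Define $s$ and $\rho$ by a regular section $\sigma_0\in H^0(X,K^m)$.
\begin{enumerate}
\item For the Hodge metric of any K\"ahler class on $X$, the distance from $\rho(\xi)$ to $\rho(H^1(X,P))$ is at most $C_n|s|$.
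\item If $f$ is polarizable, then $|Q(\rho\xi,\rho\xi)|\leqslant C_n^2|s|^2$, and the left side vanishes only if $\rho(\xi)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
After halving the radius, we may assume that $f$ is defined near $\overline\Delta$. Choose K\"ahler forms $\omega_t$ on the fibers $X_t$, smooth in $t$, with $\omega_0$ in the given class. Let $E:=f_*K^m_{\xc/\Delta}$.

By Levine's theorem, $\sigma_0$ extends to a section of $E$. For any extension $\sigma$ over $\Delta$, the set $S_\sigma$ where $\sigma_t$ is not regular is discrete and does not contain $0$. Over $\Delta\setminus S_\sigma$, the spaces $H$ form a variation of Hodge structures, in general not polarized, with $H^{n,0}=E$. Let $\theta$ be its Higgs field evaluated on $\partial_t$.

\smallskip\noindent\emph{Step 1. The Hodge norms $|\theta^qs|$ are locally bounded on $\Delta$.}
Pull-back followed by multiplication by $w$ maps the sequences
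\[
0\to\Omega^{j-1}_{\xc/\Delta}\otimes K_{\xc/\Delta}^{-1}\xrightarrow{dt\wedge}\Omega^j_{\xc}\otimes K_{\xc/\Delta}^{-1}\to\Omega^j_{\xc/\Delta}\otimes K_{\xc/\Delta}^{-1}\to0
\]
to the untwisted sequences of the family of covers, whose connecting maps give $\theta$. This is the basic diagram of \cite{VZ03}. Applying $q$ connecting maps to the section $1$ gives a class in $H^q(\xc,\Omega^{n-q}_{\xc/\Delta}\otimes K_{\xc/\Delta}^{-1})$. Represent it by a smooth form $\beta_q$ on all of $\xc$. Then $\theta^qs$ is the Dolbeault class of $w\cdot\pi^*\beta_q$ on $W_t$. In particular $\theta s(0)=\pm\rho(\xi)$, whatever the extension $\sigma$.

Over a compact subset of $\Delta$, and for small $\varepsilon$, the forms $\pi^*\omega_t+\varepsilon i\partial\dbar|w|^2$ are K\"ahler on the smooth $W_t$. They dominate $\frac12\pi^*\omega_t$ and have bounded volume. So the $L^2$ norms of $w\cdot\pi^*\beta_q$ are bounded. Since harmonic representatives minimize the $L^2$ norm, the claim follows.

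\smallskip\noindent\emph{Step 2. A polarized variation.}
We construct a continuous function $c>0$ on $\overline\Delta$, independent of $\sigma$, and for each $\sigma$ a polarized complex variation of Hodge structures $\hb=\bigoplus_{p=0}^n\hb^p$ on $\Delta\setminus S_\sigma$. It will have the following two properties.
\begin{itemize}
\item[(a)] $\hb^n=E$, with Hodge metric $h_\sigma(\tau)=c(t)\int_{X_t}|\tau|^2|\sigma|^{2/m-2}$.
\item[(b)] The sections $s_q:=\theta_{\hb}^q\sigma$ have locally bounded norm on $\Delta$.
\end{itemize}

In case (ii), let $\omega$ be the constant class, and take $\hb:=\ker(L_\omega|_{H^n})$. This is a flat sub-Hodge structure containing $H^{n,0}$. At a point where $\omega$ is K\"ahler, $Q$ polarizes it, and by openness such a point exists outside $S_\sigma$. The form $Q$ is flat, so it stays nondegenerate on $\hb$. The Hodge components are $Q$-orthogonal, so their signatures are constant. Thus $Q$ polarizes $\hb$ everywhere. Property (a) holds with $c$ constant, and (b) follows from Step 1, since $|Q(x,x)|\leqslant|x|^2$.

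In case (i), the operators $L_\alpha$ and $\Lambda_\alpha$ are flat, because $H^2(X_t,\cb)$ is constant on $\Delta$. So $\as$ is a fixed semisimple algebra of flat endomorphisms. By Proposition~\ref{module} and continuity, $H^{n,0}$ lies in a single isotypic component
\[
R\otimes\hb,\qquad\hb:=\operatorname{Hom}_{\as}(R,H),
\]
where $R$ is constant and $\hb$ is a local system. Moreover, $H_t^{n,0}=\ell_t\otimes E'_t$ for a line $\ell_t\subset R$ and a subspace $E'_t\subset\hb_t$. Both vary holomorphically, since $H^{n,0}$ does. We now split the Hodge structure between the two factors, as in \cite[1.13]{Del87}.

The operator $G_t$ acts as a derivation of $\as$. Such a derivation kills central idempotents, and is inner on $\operatorname{End}(R)$. Hence
\[
G_t=A_t\otimes1+1\otimes B_t\quad\text{on }R\otimes\hb,
\]
and we normalize $A_t$ to vanish on $\ell_t$. Then $A_t$ and $B_t$ are smooth in $t$ and semisimple with integer eigenvalues. Those of $B_t$ lie in $[0,n]$. Let $\hb^p$ be the eigenspaces of $B_t$, so that $\hb^n=E'$.

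For a grading $G$ on a flat bundle, holomorphicity and Griffiths transversality say that $\partial_tG$ and $\partial_{\bar t}G$ have weights $-1$ and $1$ for $\operatorname{ad}G$. The Higgs field is then $\partial_tG$. The derivatives of $A$ and $B$ are traceless, so these conditions pass from $G$ to $A$ and $B$. Thus $\hb$ is a complex variation of Hodge structures, and $\theta=\theta_R\otimes1+1\otimes\theta_{\hb}$.

By \eqref{weil}, $Q$ is nondegenerate on $R\otimes\hb$. Its adjunction preserves $\operatorname{End}(R)$. So $Q=Q_R\otimes Q_{\hb}$, where $Q_{\hb}$ is flat and $Q_R$ is determined up to a scalar by the module $R$. The Hodge metric is the tensor product of the forms
\[
Q_R\big(\cdot,\mathsf{w}_{\omega_t}(-1)^{A_t}\cdot\big)\quad\text{and}\quad Q_{\hb}\big(\cdot,(-1)^{B_t}\cdot\big).
\]
Each of them is therefore a scalar multiple of a Hermitian metric for which the eigenspaces are orthogonal. Rescale $Q_R$ and $Q_{\hb}$ so that both forms are positive at $t=0$. Then $Q_{\hb}$ is Hermitian, and both forms remain positive by continuity. Hence $\hb$ is polarized.

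By Proposition~\ref{module} and Schur's lemma, the lines $\ell_t\subset R$ and their metrics do not depend on $m$ or $\sigma$, up to one constant factor. Every point of $\overline\Delta$ is a regular point of some relative pluricanonical form. So $\ell$ extends to a holomorphic line bundle with a smooth metric near $\overline\Delta$. Fix a holomorphic frame $e(t)$ of $\ell$, and identify $E$ with $\hb^n$ by $\tilde\tau=e\otimes\tau$. Then (a) holds, with $c$ a constant multiple of $|e|^{-2}$.

The terms of the expansion
\[
\theta^qs=\sum_j\binom qj\,\theta_R^je\otimes s_{q-j}
\]
are mutually orthogonal, so (b) follows from Step 1. Also $\theta_Re\otimes s_0$ lies in $(\as s)\cap H^{n-1,1}$. By Proposition~\ref{module}(ii), the distance in (i) is at most $|e|\,|s_1|$ at $t=0$, while $|s|=|e|\,|s_0|$.

In both cases, it remains to find one extension $\sigma$ with $|s_1(0)|\leqslant C_n|s_0(0)|$. We normalize $|s_0(0)|=1$.

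\smallskip\noindent\emph{Step 3. Choice of $\sigma$.}
The metric $h_\sigma$ has semi-positive curvature off $S_\sigma$, as it is the metric of a top Hodge bundle. By (a), it is locally bounded below on $\Delta$. So the squared norms of holomorphic sections of $E^*$ extend subharmonically across $S_\sigma$. Trivializing $E$ and convolving the dual metric, we obtain smooth semi-positively curved metrics $h_\varepsilon\leqslant h_\sigma$ on the discs of radius $1-\varepsilon$. They are locally uniformly bounded below, and converge to $h_\sigma$ off $S_\sigma$.

For such a smooth metric on a disc of radius at most $1$, the Ohsawa--Takegoshi theorem extends a vector $v$ at $0$ to a holomorphic section of squared $L^2$ norm at most $C_0|v|^2$, with $C_0$ an absolute constant (see \cite{GZ15}). By Montel's theorem and Fatou's lemma, we get an extension $\tau$ of $\sigma_0$ with $\int_\Delta h_\sigma(\tau)\leqslant C_0$.

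Put $I(\sigma):=\int_\Delta c(t)\int_{X_t}|\sigma|^{2/m}$. H\"older's inequality gives
\[
I(\tau)\leqslant C_0^{1/m}I(\sigma)^{1-1/m}.
\]
Start with an extension defined near $\overline\Delta$ and iterate, as in \cite{BP10}. After finitely many steps we reach an extension $\sigma$ with
\begin{equation}\label{L2}
\int_\Delta|s_0|^2=I(\sigma)\leqslant2C_0.
\end{equation}

\smallskip\noindent\emph{Step 4. The maximum principle.}
Let $j\leqslant n$ be the last index with $s_j\not\equiv0$. We may assume $j\geqslant1$. We have $|s_q|^2\leqslant|\theta_{\hb}^*s_q|\,|s_{q-1}|$. So Griffiths' curvature formula gives, off $S_\sigma$,
\begin{equation}\label{curv}
\partial_t\partial_{\bar t}|s_0|^2\geqslant-|s_1|^2,\qquad
\partial_t\partial_{\bar t}\log|s_q|^2\geqslant\frac{|s_q|^2}{|s_{q-1}|^2}-\frac{|s_{q+1}|^2}{|s_q|^2},
\end{equation}
the second for $q\geqslant1$ wherever $s_q\neq0$. As $|s_0|^2$ is continuous on $\Delta$, the first inequality holds across $S_\sigma$ in the sense of distributions.

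We claim that if $|s_0|^2\leqslant b$ on a disc $\Delta(t_0,r)\Subset\Delta$, then on that disc
\begin{equation}\label{sup}
|s_1|^2\leqslant n(n+1)\,b\,\frac{r^2}{(r^2-|t-t_0|^2)^2}.
\end{equation}
Indeed, put
\[
\lambda:=\frac{r^2}{(r^2-|t-t_0|^2)^2}\prod_{x\in S_\sigma,\ |x-t_0|\leqslant r}\Big|\frac{t-x}2\Big|^{-\varepsilon}.
\]
Then $\partial_t\partial_{\bar t}\log\lambda\leqslant2\lambda$ off $S_\sigma$, and $\lambda\to\infty$ at $S_\sigma$ and at the boundary. By (b), for $1\leqslant q\leqslant j$ the function $|s_q|^2/\lambda^q$ attains a maximum $b_q>0$ at an interior point outside $S_\sigma$. Set $b_0:=b$ and $b_{j+1}:=0$. At that point \eqref{curv} gives
\[
\frac{b_q}{b_{q-1}}-\frac{b_{q+1}}{b_q}\leqslant2q.
\]
Summing over $q$ yields $b_1\leqslant j(j+1)b$. Letting $\varepsilon\to0$ proves \eqref{sup}.

Finally, let $t_0$ maximize $(\frac12-|t|)^2|s_0|^2$ on $|t|\leqslant\frac12$. Put $\delta:=\frac12-|t_0|$ and $a:=|s_0(t_0)|^2$. Then $|s_0|^2\leqslant4a$ on $\Delta(t_0,\delta/2)$. By \eqref{sup} and \eqref{curv}, the function
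\[
|s_0|^2+Ca\delta^{-2}|t-t_0|^2
\]
is subharmonic on $\Delta(t_0,\delta/4)$, for some $C\geqslant16$ depending only on $n$. The mean value inequality on the disc of radius $\delta/\sqrt C$ gives $a\delta^2\leqslant C\int_\Delta|s_0|^2$. By \eqref{L2} and the choice of $t_0$, the function $|s_0|^2$ is bounded on $|t|\leqslant\frac14$ in terms of $n$ alone. One more application of \eqref{sup} bounds $|s_1(0)|$.
\end{proof}

\subsection{Entire curves in the moduli}

\begin{proposition}\label{twistor}
The space $H^1(X,P)$ is spanned by Kodaira--Spencer classes of effectively parametrized families over $\pb^1$.
\end{proposition}

\begin{proof}
K\"ahler classes span $H^{1,1}(X)$. By \eqref{HP}, it suffices to consider $\Pi\ctr\omega_g$, with $g$ as in \S\ref{lefschetz}. Through $g$, the bivector field $\Pi$ defines a parallel skew endomorphism of the real tangent bundle which anticommutes with the complex structure $I$. Its square has constant eigenvalues. After decomposing $\Pi$ along the eigenspaces and rescaling, we may assume that this endomorphism is a complex structure $J$ on a parallel vertical subbundle $P_1$, and is zero on $P_1^\perp$.

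For $\zeta=(a,b,c)\in S^2=\pb^1$, let $I_\zeta$ be $aI+bJ+cIJ$ on $P_1$ and $I$ on $P_1^\perp$. It is parallel, so $g$ is K\"ahler for $I_\zeta$. Locally this family is the product of the twistor family of a hyperk\"ahler manifold \cite{HKLR} with a fixed complex manifold, so it is holomorphic. Its Kodaira--Spencer classes are represented by nonzero parallel tensors, and are therefore nonzero. At $I_\zeta=I$ the class is a multiple of $\Pi\ctr\omega_g$.

Let $\Omega_\zeta$ be a parallel trivialization of $\det P_1^*$ for $I_\zeta$, given by a power of the holomorphic symplectic form. Each section of $K^{m_0}$ has the form $\Omega_I^{m_0}\otimes\tau'$, where $\tau'$ is locally pulled back from the second factor. The sections $\Omega_\zeta^{m_0}\otimes\tau'$ are holomorphic for $I_\zeta$ and have no common zero. So all fibers are minimal.
\end{proof}

\begin{proposition}\label{twist}
Every nonzero $\xi\in H^1(Z,\gs_1)$ is the Kodaira--Spencer class at $0$ of an effectively parametrized family over $\cb$ with central fiber $X$.
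\end{proposition}

\begin{proof}
Local sections of $\gs_1$ are complete vector fields, and are parallel on the general fiber. So their flows commute and preserve the local sections of $\varphi_*K^{m_0}$. The flows act trivially on $R^q\varphi_*\rb$. They also act trivially on $R^1\varphi_*\oc_X$, which is torsion free by Lemma~\ref{vertical}(ii).

Represent $\xi$ by a cocycle $(v_{ij})$ for a finite cover $(Z_i)$ of $Z$. Glue the sets $\varphi^{-1}(Z_i)\times\cb$ by $(x,t)\mapsto(\exp(tv_{ij})x,t)$. This gives a proper submersion over $\cb$. Its fibers $X_t$ have maps $\varphi_t:X_t\to Z$ with $K_{X_t}^{m_0}=\varphi_t^*\oc(1)$. The Kodaira--Spencer class at $t$ is the image of $\xi$ in $H^1(X_t,T_{X_t})$. By Lemma~\ref{vertical}(iii), it is enough to prove that $X_t$ is K\"ahler.

Let $(\chi_k)$ be a partition of unity for $(Z_k)$, made of restrictions of smooth functions on $\pb^N$. The maps $\exp(t\sum_k\chi_kv_{ik})$ glue to a diffeomorphism $X\to X_t$ over $Z$. Locally over $Z$, it is homotopic to the identity in the given charts.

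\smallskip\noindent\emph{Step 1. The map $H^2_0(X_t,\rb)\to H^2_0(X_t,\oc)$ is surjective.}
Consider first $t=0$. Let $\bar\eta\in H^2_0(X,\oc)$, where $\eta$ is a holomorphic $2$-form. Then $\eta$ vanishes on a resolution of each fiber of $\varphi$. On a compact K\"ahler manifold, a class which vanishes on a resolution of an analytic subset vanishes on that subset (\cite[8.2.7]{Del74}, \cite{Fuj80}). Hence $\eta+\bar\eta\in H^2_0(X,\rb)$.

Together with Lemma~\ref{vertical}(iii), this shows that the composite
\[
H^2_0(X,\rb)\to H^1(Z,R^1\varphi_*\rb)\to H^1(Z,R^1\varphi_*\oc_X)
\]
is surjective. The regluing does not change either of these sheaves, so the diffeomorphism identifies this composite with the one for $X_t$.

By \cite{Nak88}, $Z$ has rational singularities. So $H^2(Z,\rb)$ is a pure Hodge structure with $(0,2)$-part $H^2(Z,\oc_Z)$, and it surjects onto that part. The claim now follows from \eqref{leray}.

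\smallskip\noindent\emph{Step 2. A K\"ahler form.}
Let $\omega$ be a K\"ahler form on $X$, and transport its class to $X_t$. Locally over $Z$ this class equals $[\omega]$, so its image in $H^2(X_t,\oc)$ lies in $H^2_0(X_t,\oc)$. By Step 1, we can cancel this image by subtracting an element of $H^2_0(X_t,\rb)$. The resulting class contains a closed real $(1,1)$-form $\alpha$. Near each fiber of $\varphi_t$, in one of the charts, $\alpha-\omega$ is exact. So
\[
\alpha-\omega=\partial\beta+\dbar\bar\beta
\]
for a $\dbar$-closed $(0,1)$-form $\beta$. By Lemma~\ref{vertical}(ii), after shrinking we have $[\beta]=[v\ctr\omega]$ for a section $v$ of $\gs_1$. Cartan's formula gives
\[
\exp(v)^*\omega-\omega=\partial\beta'+\dbar\bar\beta',\qquad\beta':=\int_0^1\exp(uv)^*(v\ctr\omega)\,du .
\]
The flow acts trivially on $R^1\varphi_*\oc_X$, so $\beta-\beta'$ is $\dbar$-exact near the fiber. Thus $\alpha+i\partial\dbar\psi=\exp(v)^*\omega$ there, for a smooth real function $\psi$.

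Cover $Z$ by finitely many open sets over which such functions $\psi_k$ exist, and take a partition of unity $(\chi'_k)$ as before. The form $\alpha+i\partial\dbar\sum_k(\chi'_k\circ\varphi_t)\psi_k$ is positive on $\ker d\varphi_t$. Adding a large multiple of the pull-back of the Fubini--Study form makes it K\"ahler.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{A}]
Fix $\sigma$ as in Theorem~\ref{D}. By that theorem and \eqref{HP}, the map $\rho$ induces an injection
\[
H^1(X,T_X)/\ns_X\hookrightarrow H^{n-1,1}/\rho\big(H^1(X,P)\big).
\]
So (i) follows from Proposition~\ref{schwarz}(i). Part (ii) follows from Propositions~\ref{twistor} and~\ref{twist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The pull-back of $f$ to any irreducible base over which $H^2$ is constant is polarizable. Indeed, each of the countably many classes with coefficients in $k$ has type $(1,1)$ along an analytic subset of the base. Choose a point which lies on none of the proper ones among these subsets. A K\"ahler class with coefficients in $k$ at that point has type $(1,1)$ everywhere.

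Fix $y\in V$, put $X:=U_y$, and choose $\sigma$ as in Theorem~\ref{D}. Let $B\subset H^1(X,T_X)$ be the reduced Kuranishi space. After shrinking $B$, the section $\sigma$ extends over $B$ with regular values. The cyclic covers give a flat bundle $H^n$ on $B$, with a holomorphic Hodge filtration $\mathcal F^\bullet$ and a section $s$ of $\mathcal F^n$. Consider the holomorphic $1$-form
\[
\vartheta:=\nabla s\bmod\mathcal F^n .
\]
By the diagram in Step 1 of Proposition~\ref{schwarz}, on each Zariski tangent space $\vartheta$ is, up to sign, the Kodaira--Spencer map followed by $\rho$.

Let $\mu:V_0\to B$ be a classifying map on a small neighborhood of $y$. We may assume that $V_0$ has finitely many irreducible components $V_i$, all containing $y$. For each $i$, take a constant class $\omega_i$ which has type $(1,1)$ along $V_i$ and is K\"ahler at one of its points. The numerical dimension of the canonical class is locally constant, so $c_1(K)^\kappa\omega_i^{n-\kappa}>0$.

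Let $B_i\supset\mu(V_i)$ be the analytic subset of $B$ where $\omega_i$ has type $(1,1)$. Its Zariski tangent space at $0$ lies in $\{\xi\mid\xi\ctr\omega_i=0\}$, and $\vartheta$ is injective there by Theorem~\ref{D}. The tangent vectors of $B_i$ form a closed set. So $|\vartheta(\xi)|\geqslant\varepsilon|\xi|$ for all tangent vectors of $B_i$ near $0$, with respect to fixed smooth metrics.

Along $V_i$, the pull-back of $\vartheta$ takes values in $H^{n-1,1}\cap\ker L_{\omega_i}$. This is a continuous vector bundle on $V_i$, on which a constant multiple of $Q$ is positive definite, by the signature argument in Step 2 of Proposition~\ref{schwarz}.

Now let $\gamma:\Delta\to V$ be holomorphic. The family $\gamma^*U$ is polarizable, and each germ of $\gamma$ in $V_0$ lies in some $V_i$. Apply Proposition~\ref{schwarz}(ii) after an automorphism of $\Delta$. We obtain a neighborhood $V_0'$ of $y$ and a constant $C$, both independent of $\gamma$, such that
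\begin{equation}\label{lip}
|(\mu\circ\gamma)'(t)|\leqslant\frac C{1-|t|^2}\qquad\text{whenever }\gamma(t)\in V_0'.
\end{equation}

Suppose that $y\notin\Sigma_f$ and $y'\neq y$. Then $y$ is isolated in $\mu^{-1}(0)$. Choose a neighborhood $V_0''\Subset V_0'$ of $y$ whose closure omits $y'$, and such that $\delta:=\inf_{\partial V_0''}|\mu|>0$. A chain of discs from $y$ to $y'$ gives a path made of images of Poincar\'e geodesics. Apply \eqref{lip} up to the first time this path meets $\partial V_0''$. It shows that the chain has length at least $\delta/C$. Hence $d_V(y,y')>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Assume (i). We show that every fiber $X'$ of a family over a connected base containing $X$ is projective. This gives (ii), and gives (iii) by Theorem~\ref{B}. If $\kappa=0$, then $h^{0,2}(X')=h^{0,2}(X)=0$, and we are done.

Suppose that $\kappa\geqslant1$. Let $Y\subset X$ be the intersection of $\kappa-1$ general members of $|m_0K|$. It maps to a curve in $Z$, so by (i) every class in $H^{0,2}(X)$ vanishes on $Y$. Hence $c_1(K)^{\kappa-1}$ annihilates $H^{0,2}(X)$.

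The product with $c_1(K)^{\kappa-1}$ is a flat morphism of Hodge structures. Its ranks on the Hodge components are lower semicontinuous and have constant sum, so they are constant. Thus it also annihilates $H^{0,2}(X')$. For the corresponding submanifold $Y'\subset X'$, a holomorphic $2$-form $\eta$ and a K\"ahler form $\omega$ on $X'$, it follows that
\[
\int_{Y'}\eta\wedge\bar\eta\wedge\omega^{\dim Y'-2}=0
\]
if $\dim Y'\geqslant2$. So $\eta|_{Y'}=0$. A rational class close to $[\omega]$ therefore restricts to a K\"ahler class on $Y'$, and $Y'$ is projective.

Two general points of $X'$ lie on such a connected $Y'$, hence on a compact curve. A compact K\"ahler manifold with this property is projective, by Campana's criterion \cite{Cam81}.

It is clear that (iii) implies (iv). Assume (ii), and consider a family over $\cb$ with central fiber $X$ and Kodaira--Spencer class $\xi$ at $0$. By the first paragraph of the previous proof, it is polarizable near $0$ by some class $\omega$. By analytic continuation, it is polarizable over $\cb$. Proposition~\ref{schwarz}(ii), applied to discs of arbitrarily large radius, gives $\rho(\xi)=0$. Since $\xi\ctr\omega=0$, Theorem~\ref{D} gives $\xi=0$. So (ii) implies (iv).

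Finally, assume (iv). By Propositions~\ref{twistor} and~\ref{twist}, we have $H^0(X,\Lambda^2T_X)=0$ and $H^1(Z,\gs_1)=0$. By Lemma~\ref{vertical}(ii), both $H^0(Z,R^2\varphi_*\oc_X)$ and $H^1(Z,R^1\varphi_*\oc_X)$ vanish. Then \eqref{leray} gives (i).
\end{proof}

\end{document}
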